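\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\cost}{cost}

\title{Reed--Muller codes of high rate}
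\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponent of the number of random errors corrected by a Reed--Muller code of high rate. A code with $N$ parity checks corrects at most about $N$ errors, and Abbe, Shpilka and Wigderson showed that Reed--Muller codes of very high rate correct about $\sqrt N$. We prove that the code of length $2^m$ whose checks are the polynomials of degree at most $d\le m/2$ corrects $N^{1-o(1)}$ errors when $d/\log\log m\to\infty$, and $N/m^{O(1)}$ errors when $d$ is linear in $m$. When $d/m$ has a limit in $(0,1/2)$, we also compute the entropy of the syndrome up to $o(N)$. It follows that the code then has a subcode of codimension $o(N)$ that achieves capacity.
\end{abstract}

\maketitle

\section{Introduction}

Vector spaces are finite-dimensional over $\FF_2$ and logarithms are to base $2$. We write $H$ for Shannon entropy and $h$ for the binary entropy function. The constants $C,C_0,C_1,\dots$ are absolute and at least $1$.

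\subsection*{Syndromes and random errors}
Put $n=2^m$ and $N(m,d)=\sum_{e\le d}\binom me$. We will often use that
\begin{equation}\label{eq:ratio}
\frac{m-e+1}{e}\le\frac{N(m,e)}{N(m,e-1)}\le\frac{m+1}{e}\qquad(1\le e\le m).
\end{equation}
For a word $E\colon\FF_2^m\to\FF_2$ and a set $A\subseteq\{1,\dots,m\}$, let $x_A=\prod_{i\in A}x_i$ and $\widehat E(A)=\sum_xx_AE(x)$.

\begin{definition}
The \emph{syndrome} of $E$ in degree $d$ is $\sigma_dE=(\widehat E(A))_{|A|\le d}$. The kernel of $\sigma_d$ is the \emph{Reed--Muller code} $\RM(m,m-d-1)$. It has $N=N(m,d)$ independent parity checks.
\end{definition}

Unless stated otherwise, the entries of $E$ are independent and equal to $1$ with probability $p\le1/2$. A sequence of codes \emph{corrects $pn$ random errors} if $E$ can be recovered from its syndrome with probability tending to $1$. When $pn\to\infty$, Shannon's bound says that this requires $nh(p)\le(1+o(1))N$. In particular, the number of errors is $O(N)$.

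\begin{example}
Let $d=m/4$. Then $N=n^{0.811\ldots+o(1)}$, while the minimum distance is only $2n^{1/4}$. The two reductions to erasures recalled below can certify at most $n^{0.544}$ and $n^{0.623}$ random errors, respectively. We shall see that the code corrects $N/(\log n)^{O(1)}$ of them.
\end{example}

\subsection*{Main results}
Abbe, Shpilka and Wigderson \cite{ASW} studied erasures and errors at very low and very high rate. They proved that Reed--Muller codes achieve capacity in three of these four cases. For errors at high rate they reached roughly the square root of Shannon's bound, which leaves the following problem.

\begin{question}\label{que}
Is the number of random errors corrected by a Reed--Muller code of high rate close to its number $N$ of parity checks, or is it smaller by a power of $N$?
\end{question}

Our first result says that, whenever Shannon's bound allows checks of degree $d$, a few extra degrees suffice for unique decoding.

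\begin{theorem}\label{thm:unique}
Let $2\le d\le m/2$ and $N=N(m,d)$, and suppose that $nh(p)\le N$. Then
\[ H(E\mid\sigma_{d'}E)\le 1/N\qquad\text{for all integers } d'\ge d+C\log\log N. \]
In particular, maximum-likelihood decoding of $\RM(m,m-d'-1)$ has block error probability at most $1/N$.
\end{theorem}

This answers Question~\ref{que} for all but very small $d$.

\begin{corollary}\label{cor:exponent}
Let $m\to\infty$, let $d\le m/2$ and put $N=N(m,d)$. The code $\RM(m,m-d-1)$ corrects
\begin{enumerate}
\item[(i)] $N^{1-o(1)}$ random errors if $d/\log\log m\to\infty$; and
\item[(ii)] $N/m^{O_\delta(1)}$ random errors if $d\ge\delta m$ for a fixed $\delta>0$.
\end{enumerate}
\end{corollary}

The closest earlier results that we know of are these:
\begin{itemize}
\item At constant rate, Reed--Muller codes achieve capacity for erasures \cite{KKMPSU} and for errors, both bitwise \cite{RP} and blockwise \cite{AS}.
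\item By \cite{ASW}, checks of degree $2d+1$ correct every error pattern that checks of degree $d$ correct as an erasure pattern. This was made efficient in \cite{SSV}, and the required erasure result was extended to small linear $d$ in \cite{BHSS}. With checks of degree $d$, the method yields at most $N(m,\lfloor d/2\rfloor)$ errors.
\item The reduction from errors to erasures in \cite{HSS} roughly squares the noise probability. So it yields at most $O(N^2/n)$ errors.
\end{itemize}
When $d\to\infty$ and $d/m$ stays bounded away from $1/2$, both reductions lose a power of $N$.

For linear $d$, our second result reaches Shannon's constant, with entropy in place of unique decoding.

\begin{theorem}\label{thm:entropy}
Suppose that $m\to\infty$ and $d/m\to\delta\in(0,1/2)$, and put $N=N(m,d)$. Then, uniformly in $p$,
\[ H(\sigma_dE)=\min\{N,\,nh(p)\}-o(N). \]
Consequently, if $nh(p)\le N$, then $\RM(m,m-d-1)$ has a subcode of codimension $o(N)$ that corrects $pn$ random errors.
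\end{theorem}

\begin{remark}
We do not prove that the code itself decodes uniquely when $nh(p)=(1-o(1))N$, which is the full capacity conjecture in this range. We also give no efficient decoder.
\end{remark}

We study the syndrome one degree at a time, as do Abbe, Sandon, Shashkov and Viazovska \cite{ASSV}, following Abbe and Ye \cite{AY}. In \cite{ASSV}, the polynomial Freiman--Ruzsa theorem \cite{GGMT} is used to show that the entropies of these layers polarize, which gives bitwise decoding at constant rate. At high rate the sizes of the layers grow at least geometrically, so much faster decay is needed. We show that the decay is doubly exponential.

\subsection*{Structure of the paper}
Section~\ref{sec:basics} introduces invariant sources. Section~\ref{sec:tools} shows that such a source is almost determined by few noisy copies of itself. We deduce Theorem~\ref{thm:unique} and Corollary~\ref{cor:exponent} in Section~\ref{sec:unique}, and Theorem~\ref{thm:entropy} in Section~\ref{sec:entropy}.

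\section{The basics of invariant sources}\label{sec:basics}

Let a finite group $G$ act linearly and irreducibly on a vector space $V$. None of our constants depends on $G$ or $V$.

\begin{definition}
A \emph{source} $\cX=(X\mid S)$ on $V$ is a pair of finitely-valued random variables with $X\in V$. We write $X_s$ for $X$ conditioned on $S=s$. The law of $X_S$, taken up to translation, is a random object, and we identify two sources when these objects have the same distribution. The source is \emph{invariant} if $(gX\mid S)=(X\mid S)$ for all $g\in G$. Its \emph{entropy} and \emph{density} are
\[ H(\cX)=H(X\mid S),\qquad u(\cX)=H(\cX)/\dim V. \]
\end{definition}

For independent realizations of sources $\cX=(X\mid S)$ and $\cY=(Y\mid T)$, put
\[ \cX\oplus\cY=(X+Y\mid S,T),\qquad \cX\ominus\cY=(X\mid X+Y,S,T). \]
These operations respect the identification and commute with $G$, so they preserve invariance. By the chain rule,
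\begin{equation}\label{eq:chain}
H(\cX\oplus\cY)+H(\cX\ominus\cY)=H(\cX)+H(\cY).
\end{equation}
The sources $\cX^+=\cX\oplus\cX$ and $\cX^-=\cX\ominus\cX$ are Ar\i kan's polar transforms \cite{Ari}. We read iterated signs from left to right. Note that
\[ H(\cX^-)\le H(\cX)\le H(\cX^+)\le2H(\cX). \]
We also need the Kaimanovich--Vershik inequality: for independent $X,Y,Z$,
\begin{equation}\label{eq:KV}
H(X+Y+Z)-H(X+Y)\le H(X+Z)-H(X).
\end{equation}
This is the data processing inequality $I(Z;X+Y+Z)\le I(Z;X+Z)$.

Invariance enters only through the following lemma, whose proof is the usual Harder--Narasimhan argument. We denote the quotient map $V\to V/W$ by $\pi_W$.

\begin{lemma}\label{lem:spread}
Let $(X\mid S)$ be an invariant source of density $u$. For every subspace $W\subseteq V$,
\[ H(X\mid\pi_WX,S)\le u\dim W\quad\text{and}\quad H(\pi_WX\mid S)\ge u\dim(V/W). \]
\end{lemma}
\begin{proof}
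The two inequalities are equivalent. Put $\phi(W)=H(X\mid\pi_WX,S)-u\dim W$. The pair $(\pi_WX,\pi_{W'}X)$ carries the same information as $\pi_{W\cap W'}X$, and each of its entries determines $\pi_{W+W'}X$. So submodularity of entropy gives
\[ \phi(W+W')+\phi(W\cap W')\ge\phi(W)+\phi(W'). \]
Hence a sum of maximizers of $\phi$ is a maximizer. The largest maximizer is $G$-stable, so it is $0$ or $V$, and $\phi$ vanishes at both.
\end{proof}

\section{Additive combinatorics tools}\label{sec:tools}

The \emph{Ruzsa distance} between $V$-valued random variables is
\[ \dist(X,Y)=H(X'+Y')-\tfrac12H(X)-\tfrac12H(Y), \]
where $X',Y'$ are independent copies. It satisfies the triangle inequality. If $U_W$ is uniform on a subspace $W$, then
\begin{equation}\label{eq:distW}
\dist(X,U_W)=H(\pi_WX)+\tfrac12(\dim W-H(X)).
\end{equation}
Since $H(X)\le H(\pi_WX)+\dim W$, both $H(\pi_WX)$ and $\dim W-H(X)$ are at most $2\dist(X,U_W)$.

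We use two results from \cite{GGMT}: the entropic polynomial Freiman--Ruzsa theorem and the entropic Balog--Szemer\'edi--Gowers lemma.

\begin{theorem}[{\cite[Theorem 1.8]{GGMT}}]\label{thm:PFR}
For all $V$-valued $X,Y$ there is a subspace $W$ such that $\dist(X,U_W)$ and $\dist(Y,U_W)$ are at most $6\dist(X,Y)$.
\end{theorem}

\begin{lemma}[{\cite[Lemma A.2]{GGMT}}]\label{lem:BSG}
Let $T_1,T_2$ be jointly distributed in $V$ and let $T_3=T_1+T_2$. Then
\[ \EE_{z\sim T_3}\dist\big((T_1\mid T_3=z),(T_2\mid T_3=z)\big)\le3I(T_1;T_2)+2H(T_3)-H(T_1)-H(T_2). \]
\end{lemma}

\subsection{Polarization}
The next statement is a form of the layer polarization inequality of \cite{ASSV}.

\begin{proposition}\label{prop:polar}
An invariant source $\cX$ of density $u$ satisfies $u(\cX^+)\ge u+\frac1{14}\min\{u,1-u\}$.
\end{proposition}
\begin{proof}
Put $\Delta=H(\cX^+)-H(\cX)=\EE_{s,s'}\dist(X_s,X_{s'})$. Choose $s_0$ with $\EE_s\dist(X_s,X_{s_0})\le\Delta$. Some $X_s$ is within distance $\Delta$ of $X_{s_0}$, so Theorem~\ref{thm:PFR} gives a subspace $W$ with $\dist(X_{s_0},U_W)\le6\Delta$. Hence $\EE_s\dist(X_s,U_W)\le7\Delta$. With $w=\dim W/\dim V$, Lemma~\ref{lem:spread} and \eqref{eq:distW} give
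\[ \frac{7\Delta}{\dim V}\ge u(1-w)+\frac{w-u}2=\frac{(1-w)u+w(1-u)}2\ge\frac{\min\{u,1-u\}}2.\qedhere \]
\end{proof}

\subsection{A variant of theorems of Cohen--Zakharov and Park}
Cohen and Zakharov \cite{CZ} proved that the entropy of an independent sum is almost additive modulo a subspace whose dimension is proportional to the entropy. Park \cite{Park} obtained an exponential bound for the constant of proportionality in the case of two copies of one law. We need a statement of that strength for invariant sources, and include a proof.

\begin{proposition}\label{prop:additive}
If $t>0$ and $\cX$ is an invariant source with $u(\cX)\le2^{-t}$, then $H(\cX^-)\le C_0H(\cX)/t$.
\end{proposition}

The main step adapts the ``endgame'' of \cite{GGMT}.

\begin{lemma}\label{lem:endgame}
Let $\cX$ be invariant and put $I=H(\cX^{+-})-H(\cX^{-+})$. Then
\[ H(\cX^{+--})\le74I+4u(\cX)H(\cX). \]
\end{lemma}
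\begin{proof}
Take four independent copies $(X_i,S_i)$ of $(X,S)$ and put
\[ T_1=X_1+X_2,\quad T_2=X_2+X_3,\quad T_3=X_1+X_3,\quad\Omega=(X_1+\dots+X_4,S_1,\dots,S_4). \]
Then $\cX^{+-}=(T_1\mid\Omega)$ and $\cY:=\cX^{-+}=(T_1\mid T_3,\Omega)$. So $I=I(T_1;T_3\mid\Omega)\ge0$. By symmetry, $I(T_1;T_2\mid\Omega)=I$ and the three entropies $H(T_i\mid\Omega)$ are equal.

Write $\cY=(Y\mid R)$. Given $T_3$, the variable $T_2$ is a translate of $T_1$. So Lemma~\ref{lem:BSG}, averaged over $\Omega$, gives $\EE_r\dist(Y_r,Y_r)\le3I$. By Theorem~\ref{thm:PFR}, there are subspaces $W_r$ with $\EE_r\dist(Y_r,U_{W_r})\le18I$. Hence
\[ \EE_rH(\pi_{W_r}Y_r)\le36I,\qquad\EE_r\dim W_r\le H(\cY)+36I. \]
Let $(Y',R')$ be an independent copy of $(Y,R)$. The variables $Y_r+Y'$ and $\pi_{W_r}Y_r$ determine $\pi_{W_r}Y'$, so
\[ H(Y_r\mid Y_r+Y',R')\le H(\pi_{W_r}Y_r)+H(Y'\mid\pi_{W_r}Y',R'). \]
The last term is at most $u(\cY)\dim W_r$ by Lemma~\ref{lem:spread}. Averaging over $r$ gives $H(\cY^-)\le72I+u(\cY)H(\cY)$.

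Conditioning reduces entropy, so $H(\cX^{+-+})\ge H(\cY^+)$. By \eqref{eq:chain}, this means that $H(\cX^{+--})\le H(\cY^-)+2I$. It remains to note that $H(\cY)\le2H(\cX)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:additive}]
For $t\ge0$, let $\eps(t)\in[0,1]$ be minimal such that $H(\cX^-)\le\eps(t)H(\cX)$ for all invariant sources of density at most $2^{-t}$. Let $t\ge200$ and $T=\lceil t/200\rceil\le t/100$, and take such a source. Define $\cX_0=\cX$ and $\cX_{j+1}=\cX_j^+$, and put
\[ g_j=2^{-j}H(\cX_j),\qquad a_j=2^{-j}H(\cX_j^-),\qquad b_j=2^{-j}H(\cX_j^{--}). \]
By \eqref{eq:chain}, we have $a_j=2(g_j-g_{j+1})$, so $\sum_ja_j\le2g_0$. Choose $1\le J\le T$ with $a_J\le2g_0/T$. Since $u(\cX_j^-)\le u(\cX_j)\le2^{j-t}$, we have $b_j\le\eps(t-T)a_j$ for $j\le T$.

For the source $\cX_j$, the quantity $I$ of Lemma~\ref{lem:endgame} equals $2^{j+1}(a_{j+1}-a_j+b_j/2)$. So with $c=1/74$, that lemma gives
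\[ a_j-a_{j+1}\le\tfrac12b_j-cb_{j+1}+2^{j-t}g_0. \]
Summing over $j<J$ and using $b_0\le a_0$, we get
\[ (1-c)a_0\le a_J+(\tfrac12-c)\sum_{j<J}b_j+2^{T-t}g_0\le\Big((1-2c)\eps(t-T)+\frac2T+2^{T-t}\Big)g_0. \]
This holds for every source under consideration, so
\[ t\,\eps(t)\le\frac{72}{73}\cdot\frac{100}{99}\,(t-T)\,\eps(t-T)+410. \]
The coefficient $7200/7227$ is less than $1$, and $t\,\eps(t)\le200$ for $t<200$. By induction on $\lfloor t\rfloor$, the function $t\,\eps(t)$ is bounded by an absolute constant.
\end{proof}

\subsection{A criterion for recovery from few noisy copies}
For $L$ independent copies $(Z_i,S_i)$ of a source $\cZ$, put
\[ \cZ^{\ominus L}=(Z_1\mid Z_1+Z_2,\dots,Z_1+Z_L,S_1,\dots,S_L). \]
So $\cZ^{\ominus1}=\cZ$ and $\cZ^{\ominus(L+1)}=\cZ^{\ominus L}\ominus\cZ$.

\begin{proposition}\label{prop:copies}
Let $\cZ$ be invariant with $u(\cZ)\le1/4$. If $t\ge2$ and $L\ge t^{C_1}$, then $u(\cZ^{\ominus L})\le2^{-t}$.
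\end{proposition}
\begin{proof}
We claim that every invariant source $\cY$ with $2^{-t}\le u(\cY)\le1/4$ satisfies
\begin{equation}\label{eq:contract}
u(\cY\ominus\cZ)\le\Big(1-\frac1{4t^{C_2}}\Big)u(\cY).
\end{equation}
The proposition follows: the density of $\cZ^{\ominus L}$ is non-increasing in $L$, and by \eqref{eq:contract} it cannot stay above $2^{-t}$ for $\lceil4t^{C_2+1}\rceil$ steps.

Put $\cY_0=\cY$, $\cY_{i+1}=\cY_i^+$ and $u_i=u(\cY_i)$. By Proposition~\ref{prop:polar}, we have $u_{i+1}\ge\frac{15}{14}u_i$ as long as $u_i<1/2$. Let $j$ be the first index with $u_j\ge1/2$. Then $u_{j-s}\le(14/15)^s\le2^{-s/11}$ for $1\le s\le j$, and in particular $j\le11t$. Proposition~\ref{prop:additive} and \eqref{eq:chain} give
\[ \frac{u_{j-s+1}}{2u_{j-s}}\ge\max\Big\{\frac12,\,1-\frac{6C_0}s\Big\}\ge\exp(-12C_0/s). \]
Multiplying over $s$ and using $u_j\le1$, we find that $2^ju_0\le t^{C_2}$.

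Now $\cY_j$ is a sum of $2^j$ independent copies of $\cY$. So \eqref{eq:KV} and \eqref{eq:chain} give
\[ \tfrac14\le u(\cZ\oplus\cY_j)-u(\cZ)\le2^j\big(u(\cZ\oplus\cY)-u(\cZ)\big)=2^j\big(u(\cY)-u(\cY\ominus\cZ)\big). \]
Together with $2^{-j}\ge u(\cY)/t^{C_2}$, this proves \eqref{eq:contract}.
\end{proof}

\section{Unique decoding}\label{sec:unique}

We allow vector-valued noise here, because Section~\ref{sec:entropy} needs it. Let $\cX=(X\mid S)$ be an invariant source on $V$, and place an independent copy $(X(x),S(x))$ at each $x\in\FF_2^m$. Put $\widehat X(A)=\sum_xx_AX(x)$ and $\mathbf S=(S(x))_x$.

\begin{definition}
For $0\le e\le m$, the $e$-th \emph{layer} is $X^{(e)}=(\widehat X(A))_{|A|=e}$. We write $X^{(<e)}$ for the collection of lower layers, and put
\[ \cL_{m,e}=(X^{(e)}\mid X^{(<e)},\mathbf S),\qquad u_{m,e}=u(\cL_{m,e}). \]
\end{definition}

The map $X\mapsto\widehat X$ is invertible, so
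\begin{equation}\label{eq:total}
\sum_e\binom me u_{m,e}=2^mu(\cX).
\end{equation}

The source $\cL_{m,e}$ is again invariant. To see this, let $P_e$ be the space of functions on $\FF_2^m$ of degree at most $e$, and view $X^{(e)}$ as the element $x_A\mapsto\widehat X(A)$ of $\operatorname{Hom}(P_e/P_{e-1},V)$. The group $\GL_m(\FF_2)\times G$ acts on this space. Invariance under $G$ is inherited from $\cX$. Permuting the copies by an element of $\GL_m(\FF_2)$ preserves their joint law and transforms the conditioning data bijectively. It acts on $X^{(e)}$ as prescribed, up to adding a function of $X^{(<e)}$.

The action is also irreducible. On $P_e/P_{e-1}$, the substitution $x_i\mapsto x_i+x_j$ minus the identity replaces $x_i$ by $x_j$ in the monomials that contain $x_i$ but not $x_j$, and kills the other monomials. Products of these operators give all matrix units. So a stable subspace has the form $\operatorname{Hom}(P_e/P_{e-1},V')$ with $V'\subseteq V$ stable under $G$.

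\begin{lemma}\label{lem:layers}
For $0\le e\le m$ and $j\ge1$, we have
\[ u_{m+1,e}\ge u(\cL_{m,e}^+)\qquad\text{and}\qquad u_{m+j,e+j}\le u\big(\cL_{m,e}^{\ominus2^j}\big). \]
In particular, $u_{m+1,e+1}\le u_{m,e}\le u_{m+1,e}$.
\end{lemma}
\begin{proof}
Split the noise on $\FF_2^m\times\FF_2^j$ into independent words $X_y$ on $\FF_2^m$, indexed by $y\in\FF_2^j$. For sets $A$ and $B$ of old and new coordinates, $\widehat X(A\cup B)=\sum_yy_B\widehat X_y(A)$.

First take $j=1$. The layers below $e$, together with the entries of layer $e$ that involve the new coordinate, carry the same information as $X_0^{(<e)}$ and $X_1^{(<e)}$. The other entries of layer $e$ form $X_0^{(e)}+X_1^{(e)}$. So the first inequality of Lemma~\ref{lem:spread}, applied to $\cL_{m+1,e}$, gives the first claim.

For general $j$, the layers below $e+j$ determine all $X_y^{(<e)}$. They also determine all sums $X_y^{(e)}+X_{y'}^{(e)}$, since every function on $\FF_2^j$ of even weight has degree less than $j$. The entries of layer $e+j$ that involve all new coordinates form $X^{(e)}_{(1,\dots,1)}$. Their conditional entropy is therefore at most $H(\cL_{m,e}^{\ominus2^j})$. Now apply the second inequality of Lemma~\ref{lem:spread} to $\cL_{m+j,e+j}$.
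\end{proof}

\begin{proposition}\label{prop:decay}
The sequence $u_e=u_{m,e}$ is non-increasing in $e$ and has the following properties:
\begin{enumerate}
\item[(a)] If $u_{e+1}\ge1/4$, then $1-u_e\le\frac{41}{42}(1-u_{e+1})$.
\item[(b)] If $u_e\le1/4$, then $u_{e+j}\le2^{-2^{j/C_1}}$ for $C_1\le j\le m-e$.
\item[(c)] We have $\sum_e\min\{u_e,1-u_e\}\le C_3$.
\end{enumerate}
\end{proposition}
\begin{proof}
Monotonicity is part of Lemma~\ref{lem:layers}. In (a), the number $u=u_{m-1,e}$ satisfies $u\ge u_{e+1}\ge1/4$, so $\min\{u,1-u\}\ge(1-u)/3$. Lemma~\ref{lem:layers} and Proposition~\ref{prop:polar} then give $1-u_e\le\frac{41}{42}(1-u)$. In (b), we have $u_{m-j,e}\le u_e\le1/4$, so we can combine Lemma~\ref{lem:layers} with Proposition~\ref{prop:copies} for $L=2^j$ and $t=2^{j/C_1}$. Summing (a) and (b) gives (c).
\end{proof}

We now take $V=\FF_2$, the trivial group and Bernoulli noise without side information.

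\begin{proof}[Proof of Theorem~\ref{thm:unique}]
We may assume that $d'<m$, since otherwise $\sigma_{d'}$ is injective. Monotonicity and \eqref{eq:total} give $u_{d+1}N(m,d+1)\le N$. Also $\binom m{d+1}\ge\frac12\binom me$ for all $e\le d$. Hence
\[ 1-u_{d+1}\ge\binom m{d+1}\Big/N(m,d+1)\ge\frac1{2d+3}. \]
Let $s$ be the least integer with $(41/42)^s<1/(2d+3)$, and put $e=d+1+s$. Since $N\ge2^d$, we have $s=O(\log\log N)$, so $e\le d'$ if $C$ is large. Proposition~\ref{prop:decay}(a) forces $u_e<1/4$.

For $C$ large enough, every $j>d'-e$ satisfies $j\ge\max\{C_1,s+2\}$ and $2^{j/C_1}\ge3j\log N$. For these $j$ we have $\binom m{e+j}\le Nm^{s+1+j}\le N^{2j}$. So Proposition~\ref{prop:decay}(b) gives
\[ H(E\mid\sigma_{d'}E)=\sum_{j>d'-e}\binom m{e+j}u_{e+j}\le\sum_{j\ge2}N^{-j}\le\frac1N. \]
Finally, a distribution with largest probability $q$ has entropy at least $\log(1/q)\ge1-q$. So the conditional entropy bounds the error probability of the most likely guess.
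\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
Put $g=\lceil C\log\log N\rceil$. Since $N\le(m+1)^d$, we have $g=O(\log d+\log\log m)=o(d)$. Choose $p$ with $nh(p)=N(m,d-g)$. By Theorem~\ref{thm:unique}, the code corrects $pn$ random errors. For large $m$ we have $p\ge1/n$, and hence $h(p)\le(m+2)p$. Using \eqref{eq:ratio}, we get
\[ pn\ge\frac{N(m,d-g)}{m+2}\ge\frac{N}{(m+2)(4m/d)^g}. \]
This proves (ii), since $g=O(\log m)$. For (i), note that $(4m/d)^g\le(m/d)^{3g}\le N^{3g/d}$, and that $m=N^{o(1)}$ because $d\to\infty$.
\end{proof}

\section{The entropy of the syndrome}\label{sec:entropy}

Fix $\delta\in(0,1/2)$. We call a sequence of pairs $(m,d)$ \emph{admissible} if $m\to\infty$ and $d/m\to\delta$. The plan is to assemble noise from independent pieces whose syndromes are nearly uniform, and to show that Bernoulli noise does at least as well.

\subsection{Poisson noise}
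An \emph{intensity} is a function $\nu\colon\FF_2^m\to[0,\infty)$, and its \emph{mass} is $|\nu|=\sum_x\nu(x)$. Let the entries $E_\nu(x)$ be the parities of independent Poisson variables with means $\nu(x)$, and put
\[ \Delta_{m,d}(\nu)=N(m,d)-H(\sigma_dE_\nu). \]
A number $r\ge0$ also denotes the constant intensity of mass $r$. It gives Bernoulli noise with $p=(1-\exp(-2r/n))/2$.

\begin{lemma}\label{lem:jensen}
For intensities $\nu,\nu'$, the function $s\mapsto\Delta_{m,d}(\nu+s\nu')$ is convex and non-increasing on $[0,\infty)$. If $\nu=\sum_i\xi_i\nu_i$ is a finite sum with fixed intensities $\nu_i$ and independent integrable $\xi_i\ge0$, then $\Delta_{m,d}(\EE\nu)\le\EE\Delta_{m,d}(\nu)$.
\end{lemma}
\begin{proof}
Adding intensities corresponds to adding independent words. This gives monotonicity, and \eqref{eq:KV} gives midpoint convexity, which suffices by continuity. For the last claim, apply Jensen's inequality to one $\xi_i$ at a time.
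\end{proof}

Put $\ell(m)=(1-h(\delta))m$. This is asymptotically the entropy per error when $nh(p)=N(m,d)2^{o(m)}$. Fix $M>1$ and define
\[ \Gamma(m,d)=\min_{r\ge0}\frac{\ell(m)r+M\Delta_{m,d}(r)}{N(m,d)}\le M. \]
Let $\gamma$ be the largest limit of $\Gamma$ along an admissible sequence; it exists by a diagonal argument. Theorem~\ref{thm:entropy} will follow from the next statement.

\begin{proposition}\label{prop:gamma}
We have $\gamma\le1$.
\end{proposition}

\subsection{Random erasures}
For $a\in\FF_2^K$ and $s\ge0$, let $\ev_s(a)=(a_A)_{|A|\le s}$. Sample a Poisson number of independent uniform points $a$, with mean $r$, and let $R(r)$ be the expected rank of their vectors $\ev_s(a)$. Put
\[ \rho(K,s)=1-\frac{R(N(K,s))}{N(K,s)}\in[0,1]. \]
We only need $\rho(K,s)$ to be small for most $s$. The proof combines the area argument of \cite{KKMPSU} with Friedgut's principle \cite{Fri} that coarse thresholds occur at rational exponents.

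We use the orthonormal Fourier basis $\chi_S$ for the $p$-biased measure, where $p\le1/2$. For a function $\psi$ and a set $T$, the mean square of the iterated discrete derivative of $\psi$ along $T$ is
\[ I_T(\psi)=(p(1-p))^{-|T|}\sum_{S\supseteq T}\widehat\psi(S)^2. \]
The hypercontractive inequality of Keevash, Lifshitz, Long and Minzer \cite[Theorem 1.3]{KLLM} implies that, if $\psi$ is homogeneous of degree $l$ and $\|\psi\|_2=1$, then
\begin{equation}\label{eq:hyper}
\|\psi\|_4^4\le5^{4l}\max_TI_T(\psi).
\end{equation}

\begin{lemma}\label{lem:erasure}
Let $0<\delta'<1/2$ and $0<\eps<1$. The number of integers $0\le s\le\delta'K$ with $\rho(K,s)>\eps$ is bounded independently of $K$.
\end{lemma}
\begin{proof}
Implied constants depend only on $\eps$. Assume that $K$ is large and $\rho(K,s)>\eps$, and put $N=N(K,s)$. By affine symmetry, the probability $\alpha(r)$ that $\ev_s(a)$ lies in the span of the sample does not depend on $a$. It is non-decreasing in $r$, and $R'=1-\alpha$. Testing $N$ points whose vectors form a basis shows that $R(r)\ge\alpha(r)N$. So $\alpha(N)<1-\eps$ and $\int_0^N\alpha>\eps N$. It follows that
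\[ \eps/2\le\alpha(r)\le1-\eps\qquad\text{for }(1-\eps/2)N\le r\le N. \]

Each point is sampled independently with probability $p=1-\exp(-r2^{-K})$. On this interval $p\asymp N2^{-K}$ and $p\le\eps/4$. Let $f$ be the indicator that $\ev_s(0)$ lies in the span of the vectors of the non-zero sampled points. It is a monotone, $\GL_K(\FF_2)$-invariant function of a subset of $\FF_2^K\setminus\{0\}$. Since $\alpha-p\le\EE f\le\alpha$, its variance is at least $\eps^2/4$. By Russo's formula and the mean value theorem, some $r$ in the interval satisfies
\[ \sum_S|S|\widehat f(S)^2\le r\frac{d}{dr}\EE f\le\frac2\eps. \]
So the non-empty sets of size at most $L=16/\eps^3$ carry Fourier weight at least $\eps^2/8$. They form $O(1)$ orbits, so one orbit $\tau$ has weight $\omega=\sum_{S\in\tau}\widehat f(S)^2\gg1$.

The orbit of a set $T$ with $|T|\le L$ has size $\asymp2^{K\dim\langle T\rangle}$. Put $w(T)=p^{|T|}2^{K\dim\langle T\rangle}$, and let $w$ be the least value of $w(T)$ over the non-empty subsets $T$ of members of $\tau$. We show that $w\asymp1$. First, $I_T(f)\le4^{|T|}$. Summing over the orbit of a minimizing $T$ gives $\omega\ll w$.

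Second, fix a point $x\ne0$ and put $w_1=p2^K$. Let $g$ be the indicator that $x$ is pivotal for $f$. By transitivity, $\EE g\ll1/w_1$. Let $\psi$ be the sum of $\chi_{S\setminus\{x\}}$ over the members $S\ni x$ of $\tau$, scaled to have norm $1$. Of these members, the proportion containing a given set $T\ni x$ is $O(2^{K-K\dim\langle T\rangle})$. Hence \eqref{eq:hyper} gives $\|\psi\|_4^4\ll w_1/w$. Since $\widehat f$ is constant on $\tau$, H\"older's inequality yields
\[ \omega\le w_1\langle g,\psi\rangle^2\le w_1(\EE g)^{3/2}\|\psi\|_4^2\ll w^{-1/2}. \]

Thus $w\asymp1$, which means that $N(K,s)\asymp2^{K(1-b/a)}$ for some integers $1\le b\le a\le L$. By \eqref{eq:ratio}, $N(K,s)$ grows geometrically for $s\le\delta'K$. So each pair $(a,b)$ accounts for a bounded number of $s$.
\end{proof}

\subsection{Down-sets of blocks}
Fix $k\ge1$. We consider words $E$ on $\FF_2^k\times\FF_2^{m'}$, with restrictions $E_b$ for $b\in\FF_2^k$, and intensities that depend only on $b$. For $0\le i\le k$ and $0\le j\le m'$, the \emph{block} $E^{(i,j)}$ consists of the $z_{ij}=\binom ki\binom{m'}j$ entries of $\widehat E$ of bidegree $(i,j)$. We order the blocks first by $j$ and then by $i$, and put
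\[ \Delta^{ij}(\nu)=z_{ij}-H\big(E_\nu^{(i,j)}\mid\text{earlier blocks of }E_\nu\big)\ge0. \]
A translation of $\FF_2^k$ changes each block by a function of the earlier ones, so it preserves these numbers. A \emph{down-set} is a set $\cD$ of blocks that is closed under decreasing $i$ or $j$. We define
\[ z(\cD)=\sum_{(i,j)\in\cD}z_{ij},\qquad\cost(\cD,\nu)=\ell(m')|\nu|+M\sum_{(i,j)\in\cD}\Delta^{ij}(\nu). \]

\begin{lemma}\label{lem:any}
Let $(m',d)$ be admissible and let $w$ be fixed. Suppose that the down-set $\cD$ contains all blocks with $j\le d-w$ and none with $j>d$. Then $\cost(\cD,\nu)\le(\gamma+o(1))z(\cD)$ for some $\nu$.
\end{lemma}
\begin{proof}
Let $j_b$ be maximal with $(|b|,j_b)\in\cD$, where $|b|$ is the Hamming weight. On $\{b\}\times\FF_2^{m'}$, take the constant intensity $r_b$ that attains $\Gamma(m',j_b)$.

Fix $j$, and let $(0,j),\dots,(i,j)$ be the blocks of $\cD$ with this $j$. The blocks before $(0,j)$ carry the same information as all $E_b^{(<j)}$. Condition also on the words $E_b$ with $|b|>i$. Then the blocks $(0,j),\dots,(i,j)$ determine the layers $E_b^{(j)}$ with $|b|\le i$, by a unitriangular system. So their conditional entropies add up to at least $\sum_{|b|\le i}H(E_b^{(j)}\mid E_b^{(<j)})$. Summing over $j$ gives $\sum_\cD\Delta^{ij}(\nu)\le\sum_b\Delta_{m',j_b}(r_b)$. Hence
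\[ \cost(\cD,\nu)\le\sum_b\Gamma(m',j_b)N(m',j_b)\le(\gamma+o(1))z(\cD).\qedhere \]
\end{proof}

Polarization provides particular down-sets whose cost is almost optimal. Put $\gamma_\eps=(1+2M\eps)/(1-2\eps)$.

\begin{lemma}\label{lem:cheap}
For $0<\eps<1/4$ there are positive integers $k,w$, depending only on $\eps$ and $\delta$, with the following property. For admissible $(m',d')$ with $m'$ large, there are a down-set $\cD$ and a constant intensity $\nu$ such that
\begin{enumerate}
\item $\cD$ contains all blocks with $j<d'-w$ and none with $j>d'+w$;
\item $z(\cD)\ge N(m',d')$; and
\item $\cost(\cD,\nu)\le(\gamma_\eps+o(1))z(\cD)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $N'=N(m',d')$ and choose $\nu$ so that each $E_b$ has entropy $N'$. Then $\ell(m')|\nu|=(1+o(1))2^kN'$. Let $u_j$ be the densities of the layers of $E_b$. We have $u_j\le N'/N(m',j)$, so \eqref{eq:ratio} gives $u_j\le1/4$ for some $j\le d'+O_\delta(1)$. It also gives $N(m',d'+s)\le(2/\delta)^sN'$ for $s\ge0$. By Proposition~\ref{prop:decay}(b) and \eqref{eq:ratio}, we can therefore choose $w$ such that
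\[ \sum_{j>d'+w}\binom{m'}ju_j\le\eps N'\qquad\text{and}\qquad N(m',d'-w)\le\eps N'. \]
Then choose $k$ with $C_3(2/\delta)^w/\sqrt k\le\eps$.

Let $i(j)\in\{-1,\dots,k\}$ be maximal with $N(k,i(j))\le2^ku_j$. Let $\cD$ consist of all blocks with $j<d'-w$, together with those for which $|j-d'|\le w$ and $i\le i(j)$. This is a down-set because $u_j$ is non-increasing. Since $\binom ki\le2^k/\sqrt k$, we have $N(k,i(j))\ge2^k(u_j-1/\sqrt k)$. With \eqref{eq:total}, this gives $z(\cD)\ge(1-2\eps)2^kN'\ge N'$.

For fixed $j$, the blocks $(i,j)$ are the layers obtained by placing copies of the invariant source $\cL_{m',j}$ at the points of $\FF_2^k$. So their densities $v_i$ are non-increasing. By \eqref{eq:total} and Proposition~\ref{prop:decay}(c),
\[ \sum_i\binom kiv_i=2^ku_j,\qquad\sum_i\binom ki\min\{v_i,1-v_i\}\le\frac{C_32^k}{\sqrt k}. \]
The first relation implies that
\[ \sum_{i\le i(j)}\binom ki(1-v_i)\le\sum_{i>i(j)}\binom kiv_i. \]
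Either all $v_i$ on the left are at least $1/2$, or all $v_i$ on the right are at most $1/2$. In both cases the left side is at most $C_32^k/\sqrt k$. So the blocks of $\cD$ with $|j-d'|\le w$ contribute at most $\eps2^kN'$ to $\sum_\cD\Delta^{ij}(\nu)$. The other blocks of $\cD$ have total size at most $\eps2^kN'$. This proves (3).
\end{proof}

\subsection{Assembling the noise}

\begin{proof}[Proof of Proposition~\ref{prop:gamma}]
Suppose that $\gamma>1$. Choose $\eps\in(0,1/4)$ with $\gamma_\eps<\gamma$, take $k,w$ from Lemma~\ref{lem:cheap}, and let $K$ be a large constant. Let $(m,d)$ be admissible with $\Gamma(m,d)\to\gamma$, and put $N=N(m,d)$ and $m'=m-K-k$. We write $\FF_2^m=\FF_2^K\times\FF_2^k\times\FF_2^{m'}$, and give the block $(i,j)$ the multiplicity $\mu(i,j)=N(K,d-i-j)$. Counting monomials gives $\sum_{i,j}\mu(i,j)z_{ij}=N$.

\smallskip\noindent\emph{Decomposing $\mu$.}
Let $Q$ be the set of multiples $q$ of $2w+k+2$ with $|q-\delta K|\le\sqrt K$. For $q\in Q$, let $\cD^q$ be the down-set of Lemma~\ref{lem:cheap} for $d'=d-q$, and put $c_q=\binom K{q-w-k}$. We claim that
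\[ \mu'=\mu-\sum_{q\in Q}c_q\mathbf 1_{\cD^q} \]
is non-increasing in $i$ and in $j$. A unit step up from $(i,j)$ lowers $\mu$ by $\binom Ks$, where $s=d-i-j$. It can leave $\cD^q$ only if $q-w-k\le s\le q+w+1$. This holds for at most one $q\in Q$, and in that case $s\le K/2$, so that $\binom Ks\ge c_q$. This proves the claim.

The function $\mu'$ vanishes for $j>d$, so it is non-negative. It takes its maximal value for all $j\le d-k-K$. So it is the sum of the indicators of its non-empty level sets $\{\mu'\ge t\}$, $t=1,2,\dots$, and Lemma~\ref{lem:any} applies to each of them. Take these level sets, together with $c_q$ copies of each $\cD^q$, with the intensities given by the two lemmas. We obtain $2^K$ pairs $(\cD_t,\nu_t)$ such that each block $(i,j)$ lies in exactly $\mu(i,j)$ of the $\cD_t$. Moreover,
\begin{equation}\label{eq:cost}
\sum_t\cost(\cD_t,\nu_t)\le\big(\gamma-\theta(\gamma-\gamma_\eps)+o(1)\big)N,\qquad\theta=\frac1N\sum_{q\in Q}c_qz(\cD^q).
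\end{equation}
We have $c_q\ge(\delta/2)^{w+k}\binom Kq$ and $N(m',d-q)/N\to\delta^q(1-\delta)^{K+k-q}$. By the local limit theorem for the binomial distribution, each $q\in Q$ contributes at least a constant times $K^{-1/2}$ to $\theta$. Hence $\liminf_m\theta\ge\theta_0$, where $\theta_0>0$ does not depend on $K$.

\smallskip\noindent\emph{Placing the pieces.}
For each $t$ and each $(a,b)\in\FF_2^K\times\FF_2^k$, take an independent Poisson variable with mean $2^{-K-k}$. Place that many copies of $\nu_t$, translated by $b$, on $\{a\}\times\FF_2^k\times\FF_2^{m'}$. We call these copies \emph{pieces}, and denote their sum by $\nu$. The intensity $\EE\nu$ is constant, of mass $r=\sum_t|\nu_t|$. By Lemma~\ref{lem:jensen}, $\Delta_{m,d}(r)\le\EE\Delta_{m,d}(\nu)$.

Fix the pieces. A piece $g$ has a position $a_g$, a down-set $\cD_g$, an intensity $\nu_g$ and a word $E_g$, and these words are independent. The syndrome $\sigma_dE_\nu$ consists of the tensors
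\[ O^{ij}=\sum_g\ev_{d-i-j}(a_g)\otimes E_g^{(i,j)}\qquad(i+j\le d). \]
Among the pieces with $(i,j)\in\cD_g$, choose a maximal set $\mathcal B$ whose vectors $\ev_{d-i-j}(a_g)$ are linearly independent. Condition on the earlier blocks of all pieces, which determine the earlier tensors, and on the words of all pieces outside $\mathcal B$. Then $O^{ij}$ determines $E_g^{(i,j)}$ for every $g\in\mathcal B$. Hence
\[ H(O^{ij}\mid\text{earlier tensors})\ge|\mathcal B|z_{ij}-\sum_{g:\,(i,j)\in\cD_g}\Delta^{ij}(\nu_g). \]
The positions of the pieces with $(i,j)\in\cD_g$ form a uniform Poisson sample with mean size $\mu(i,j)$. So $\EE|\mathcal B|=\mu(i,j)(1-\rho(K,d-i-j))$. Summing over the blocks gives
\begin{equation}\label{eq:def}
\Delta_{m,d}(r)\le\sum_t\sum_{(i,j)\in\cD_t}\Delta^{ij}(\nu_t)+\sum_{s\ge0}\binom{m-K}{d-s}N(K,s)\rho(K,s).
\end{equation}

\smallskip\noindent\emph{The error term.}
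Let $A$ be a uniformly random set of at most $d$ coordinates. The last sum in \eqref{eq:def} equals $N\cdot\EE\rho(K,s)$ for
\[ s=(d-|A|)+|A\cap\{1,\dots,K\}|. \]
As $m\to\infty$, the two summands converge in law to independent variables. The first is geometric with ratio $\delta/(1-\delta)$, and the second is binomial with parameters $K$ and $\delta$. Their sum takes each value with probability $O_\delta(K^{-1/2})$. For fixed $\delta'\in(\delta,1/2)$, it exceeds $\delta'K$ with probability tending to $0$ as $K\to\infty$. By Lemma~\ref{lem:erasure}, the last sum in \eqref{eq:def} is therefore at most $(\eta_K+o(1))N$, where $\eta_K\to0$ as $K\to\infty$.

Since $\ell(m)/\ell(m')\to1$, the estimates \eqref{eq:cost} and \eqref{eq:def} give
\[ \gamma=\lim\Gamma(m,d)\le\gamma-\theta_0(\gamma-\gamma_\eps)+M\eta_K. \]
For large $K$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
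Clearly $H(\sigma_dE)\le\min\{N,nh(p)\}$. By Lemma~\ref{lem:jensen}, the function $F(r)=H(\sigma_dE_r)$ is concave and non-decreasing, and $F(0)=0$. Proposition~\ref{prop:gamma} gives $r_0\le(1+o(1))N/\ell(m)$ with $F(r_0)\ge(1-1/M-o(1))N$. As $M$ is arbitrary, we get
\[ F(r)\ge(1-o(1))\min\{N,\ell(m)r\} \]
uniformly in $r$. By monotonicity, it suffices to consider $nh(p)\le N$. If $nh(p)\le N/m$, the claim is trivial. Otherwise $\log(1/p)=(1+o(1))\ell(m)$, so the corresponding $r$ satisfies $nh(p)=(1+o(1))\ell(m)r$. This proves the formula.

If $nh(p)\le N$, it follows that $H(E\mid\sigma_dE)\le\eta^2N$ for some $\eta\to0$ with $\eta N\to\infty$. By Markov's inequality, with probability at least $1-\eta$, the word $E$ has conditional probability at least $2^{-\eta N}$ given its syndrome. There are at most $2^{\eta N}$ such words for each syndrome. So $\lceil2\eta N\rceil$ uniformly random parity checks separate $E$ from the others, except with probability at most $2^{-\eta N}$. Some fixed choice of these checks therefore defines the required subcode.
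\end{proof}

\end{document}
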